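\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KW}{\mathrm{KW}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MH}{\mathcal H}
\newcommand{\MC}{\mathcal C}
\newcommand{\MG}{\mathcal G}
\newcommand{\MB}{\mathcal B}
\newcommand{\MD}{\mathcal D}
\newcommand{\ME}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\MU}{\mathcal U}
\newcommand{\fn}{\mathfrak n}
\newcommand{\tM}{\widetilde M}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
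\newcommand{\we}{\wedge}
\newcommand{\pa}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}
\title[Wall-crossing for Nahm pole solutions]{Wall-crossing for Nahm pole solutions of the twisted Kapustin-Witten equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the count of Nahm pole solutions of the Kapustin-Witten equations on a compact $4$-manifold with boundary is not a smooth invariant, for any twisting parameter $t\in(0,\infty)$. On the product of the Hantzsche-Wendt rational homology sphere with an interval, we compute the count for every metric near the flat one and off three explicit walls. It jumps across the walls, where solutions diverge to a $\ZZ/2$ harmonic $1$-form.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a compact oriented Riemannian $4$-manifold with boundary, and $E$ the adjoint bundle of an $SU(2)$ bundle over $M$. For $t\in(0,\infty)$, the twisted Kapustin-Witten equations \cite{KW} for a connection $\mathbf A$ and an $E$-valued $1$-form $\Phi$ read
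\begin{equation}\label{TKW}
F_{\mathbf A}-\Phi\we\Phi+\frac{t-t^{-1}}2d_{\mathbf A}\Phi+\frac{t+t^{-1}}2\star d_{\mathbf A}\Phi=0,\qquad d_{\mathbf A}\star\Phi=0 .
\end{equation}
Write $t=\tan(\frac\pi4-\frac32\beta)$ with $|\beta|<\pi/6$. A \emph{framing} of $E$ is an oriented isometry $e:T\pa M\to E|_{\pa M}$. The tilted Nahm pole condition asks that $\mathbf A\sim y^{-1}e\sin\beta$ and $\Phi\sim y^{-1}e\cos\beta$ at distance $y$ from $\pa M$. The untwisted theory is the case $t=1$, $\beta=0$.

Witten \cite{W} proposed that counting such solutions, with additional singularities along a knot, computes the Jones polynomial. Gaiotto and Witten \cite{GW} argued that the problem behaves better when $t\ne1$, and He and Mazzeo \cite{HM1} confirmed their prediction that the dimensionally reduced solutions are then parametrized by opers. Mazzeo and Witten \cite{MW} showed that at $t=1$ the boundary problem is Fredholm of index $-3\chi(M)$. This has led to the hope that counting solutions gives invariants of $4$-manifolds with boundary; see the introduction of \cite{He}. The difficulty is compactness. Taubes \cite{T} showed that a divergent sequence of Nahm pole solutions on a half-cylinder has a renormalized limit which is a weak $\ZZ/2$ harmonic $1$-form. Noncompact moduli spaces are known for special metrics \cite{HM2}, but this does not decide whether the count for generic metrics is an invariant. We show that it is not, and that twisting does not help.

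Let $T=\RR^3/\ZZ^3$, and let $V\cong(\ZZ/2)^2$ be the group acting freely on $T$ with generators
\[
x\mapsto(x_1+\tfrac12,\tfrac12-x_2,-x_3),\qquad x\mapsto(-x_1,x_2+\tfrac12,\tfrac12-x_3).
\]
The quotient $Y=T/V$ is the Hantzsche-Wendt manifold, a rational homology sphere. From now on
\[
M=Y\times[0,1]_y,\qquad \tM=T\times[0,1]_y ,
\]
oriented by $dx_1\we dx_2\we dx_3\we dy$. We write $g_0$ for the flat product metric, and consider all smooth metrics which are products on $\{y\le\frac1{10}\}$ and $\{y\ge\frac9{10}\}$. Let $E^{(i)}$ be the pullback of $TY$, framed by the identity at $y=0$ and by the reflection in the $i$-th coordinate direction at $y=1$.

For $g$ near $g_0$, let $v_j$ and $\zeta_j$ be the harmonic forms on $\tM$, with absolute boundary conditions, in the classes of $dx_j$ and $\star_{g_0}(dx_j\we dy)$. The form $v_j$ has no zeros and descends to a $\ZZ/2$ harmonic $1$-form on $M$. Choose an oriented orthonormal frame $(f_1,f_2,f_3)$ of $\pa\tM$, close to a constant frame, with $f_1$ pointing along $v_j$. Then $\alpha_j=\lan\nabla f_2,f_3\ran$ is the Levi-Civita connection form of the plane field $\ker v_j$. Define
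\begin{equation}\label{oj}
o_j(g)=\int_{\pa\tM}\alpha_j\we\zeta_j,\qquad j=1,2,3 .
\end{equation}
This is a smooth function of $g$, and it does not depend on the frame.

Let $\MM^\beta(E,g)$ be the moduli space of tilted Nahm pole solutions on the framed bundle $E$. It is the zero set of a Fredholm section of index $0$. When it is compact, we write $N^\beta(E,g)\in\ZZ/2$ for the degree of this section. This is the parity of the number of solutions if they are all nondegenerate, and in general the parity after a small generic perturbation. Any orientation of the determinant line refines it to a signed count.

\begin{theorem}\label{main}
For every $t\in(0,\infty)$ there is a neighborhood $\MU$ of $g_0$ such that the following hold.
\begin{itemize}
\item[i)] If $g\in\MU$ and $o_1(g)o_2(g)o_3(g)\ne0$, then $\MM^\beta(E,g)$ is compact for every framed bundle $E$. Its count is zero unless $E$ is isomorphic to some $E^{(i)}$.
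\item[ii)] For such $g$, and $\{i,j,l\}=\{1,2,3\}$,
\[
N^\beta(E^{(i)},g)=\tfrac12\big(\sgn o_j(g)+\sgn o_l(g)\big)\mod 2 .
\]
For any orientation of the determinant line, the same formula gives the signed count, up to an overall sign independent of $g$.
\item[iii)] Each of the eight sign patterns of $(o_1,o_2,o_3)$ is attained by product metrics $g_Y+dy^2$ arbitrarily close to $g_0$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{noninv}
For every $t\in(0,\infty)$, the count $N^\beta(E^{(i)},g)$ equals $1$ on one nonempty open set of metrics and $0$ on another. No nonzero linear combination of the signed counts on $E^{(1)},E^{(2)},E^{(3)}$ is independent of $g$.

Along every smooth path in $\MU$ joining the two open sets there is a divergent sequence of solutions. Its metrics converge to a point of a wall $\{o_j=0\}$, and after rescaling $\lan\Phi\otimes\Phi\ran$ converges in $L^1_{\rm loc}$ to $v_j\otimes v_j$.
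\end{theorem}

These results do not contradict the conjecture on the Jones polynomial, since the forms $v_j$ come from the fundamental group of $Y$. They show that an extension of the count to general $4$-manifolds, even to those with $b_1=b_2=0$, needs a correction term.

The closest earlier result is the wall-crossing formula of Doan and Walpuski \cite{DW} for the Seiberg-Witten equations with two spinors on $3$-manifolds; see also \cite{P}. The expectation that $\ZZ/2$ harmonic limits cause wall-crossing comes from that theory. Our starting point is the Weitzenb\"ock formula of \cite[Section 2.2]{MW}. The shift of the connection in Section \ref{S:eq} follows the construction of tilted poles in \cite{GW}, and the flat solutions are the classical solutions of Nahm's equations with two poles \cite{BPP}.

The main work is an estimate valid for all solutions, however large. In a frame adapted to $v_j$ we write down the boundary layer of a large solution, and we bound the energy of any solution relative to this layer, uniformly in its size. A flux identity then shows that large solutions exist only near the walls. Away from the walls, the count is computed by deformation to the flat metric.

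\section{The Twisted Equations and the Moduli Space}\label{S:eq}
\subsection{Removing the tilt}
We identify the bracket on $E$ with the cross product. Set $\mathbf A=A+\phi\sin\beta$, $\Phi=\phi\cos\beta$ and $\gamma=2\sin\beta$, so that $|\gamma|<1$. For $u=(A,\phi)$ define
\begin{equation}\label{KWdef}
\KW(u)=\big((1+\gamma\star)F_A-\phi\we\phi+\star d_A\phi,\ d_A^*\phi\big).
\end{equation}
The two coefficients in \eqref{TKW} are $-\tan3\beta$ and $\sec3\beta$, and $\cos3\beta=(1-\gamma^2)\cos\beta$. Substituting, the $2$-form in \eqref{TKW} is $(1+\gamma\star)^{-1}$ times the one in \eqref{KWdef}. The tilted problem is therefore $\KW(u)=0$ with the ordinary Nahm pole.

\subsection{The moduli space}
Let $\varrho$ be a smooth function, positive in the interior, which equals the distance to $\pa M$ near $\pa M$. Let $\om$ be the Levi-Civita connection of $\pa M$, transferred to $E$ by the framing. Fix a pair $u_*$ equal to $(\om,e/\varrho)$ near $\pa M$. There $\KW(u_*)=((1+\gamma\star)F_\om,0)$ is bounded. Put
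\[
\MH^m=\{w:\varrho^{i-1}\nabla^iw\in L^2,\ 0\le i\le m\},\qquad\MC=u_*+\MH^3 .
\]
By Hardy's inequality $\MH^1$ is the usual space $H^1_0$. Let $\MG$ be the group of automorphisms of $E$ lying in $1+\varrho\MH^4$. These lift to $SU(2)$ gauge transformations equal to $\pm1$ on each boundary component. Set $\MB=\MC/\MG$ and
\[
\MM^\beta(E,g)=\{u\in\MC:\KW(u)=0\}/\MG .
\]
These function spaces are the ordinary Sobolev spaces of the complete metric $\varrho^{-2}g$, so $\KW:\MC\to\varrho^{-1}\MH^2$ is smooth. When $g$ varies, we carry the framing along by orthonormalizing the coordinate frame.

\begin{remark}
This is the Sobolev form of the boundary condition of \cite{MW}, with weight $\frac12$ in the interval $(-1,1)$ between indicial roots. The term $\gamma\star F_A$ changes the indicial operator by a strictly triangular term, so the roots do not depend on $\beta$.
\end{remark}

\subsection{An auxiliary perturbation}
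Fix a smooth function $b(y)\ge0$ of integral $1$, supported in $(\frac13,\frac23)$. Let $\varpi_j$ be the constant multiple of $b\,dx_j\we dy$ with $\int_{\tM}\varpi_j\we\zeta_j=1$. Write $\phi=\sum_{j\le3}\xi_jv_j+\xi_4dy$, and for $\tau\in\RR^3$ put
\[
U_\tau=\frac{\sum_{j\le3}\tau_j|\xi_j|^2}{(1+\sum_{j\le3}|\xi_j|^2)^{1/2}},\qquad \mathcal T_\tau(\phi)=\sum_{j\le3}\frac{\pa U_\tau}{\pa\xi_j}\,\varpi_j .
\]
The $2$-form $\mathcal T_\tau$ descends to $M$ and is gauge equivariant. It is $O(|\tau|)$, as are its derivatives with respect to $\phi$. We study
\begin{equation}\label{pert}
\KW(u)=(\mathcal T_\tau(\phi),0).
\end{equation}

Throughout, $\ep=\|g-g_0\|_{C^{10}}$ and $|\tau|$ are small, and $\MU$ is a ball in this norm. The smallness required, and the constants in $\lesssim$ and $O(\cdot)$, depend only on $\beta$. We work with $V$-equivariant fields on $\tM$. Unmarked norms are $L^2$ norms, and a subscript such as $r\le R$ indicates the region of integration.

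\section{A Weitzenb\"ock Formula}\label{S:W}
The constructions in this section and the next depend on a direction $j$. We take $j=1$ and write $v=v_1$. The other cases are obtained by cyclic permutation.

\subsection{The adapted frame}
Orthonormalize $(v,dy,dx_2,dx_3)$, in this order, for the metric $\hat g=|v|^2g$. This gives a coframe $(\theta^1,\theta^4,\theta^2,\theta^3)$ with $\theta^1=v$, which is $O(\ep)$-close in $C^3$ to the coordinate coframe. Let $e_\mu$ be the dual frame. We use $\hat g$ for all norms, and write
\[
\phi=\sum_\mu\phi_\mu\theta^\mu,\qquad \phi^\perp=\sum_{\mu\ge2}\phi_\mu\theta^\mu,\qquad D_\mu=\nabla^A_{e_\mu}.
\]
Greek indices run from $1$ to $4$ and Latin ones from $1$ to $3$. When $a,b,c$ occur together, they are in cyclic order.

Near $y=1$ we reverse the signs of $\theta^2$ and $\theta^4$. This only changes the signs of some components below, and makes $e_4$ the inward normal at both ends. The integral curves of $e_4$ issuing from $\pa\tM$ are called \emph{rays}. Their parameter $r$ is used for $r\le\frac25$ and extended by $\frac25$ elsewhere.

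The metric is a product near $\pa\tM$, so $v$ extends evenly across the boundary. Under this reflection $\theta^1,\theta^2,\theta^3$ are even, while $\theta^4$ and $r$ are odd. In particular,
\begin{equation}\label{parity}
d\theta^a(e_4,e_b)=O(\ep r),\qquad d\theta^4(e_a,e_b)=O(\ep r).
\end{equation}

We regard $(\phi_1,\phi_2,\phi_3)$ as the columns of a $3\times3$ matrix, still denoted $\phi$. Its cofactor matrix has columns $(\cof\phi)_a=[\phi_b,\phi_c]$. The matrix $P=(\phi^T\phi)^{1/2}$ is gauge invariant and is a Lipschitz function of $\phi$ \cite{AY}. Following \cite{MW}, put
\[
W_a=D_4\phi_a+[\phi_b,\phi_c],\qquad
S(u)=\big((F_{\mu\nu})_{\mu<\nu},\ D_a\phi_b,\ D_\mu\phi_4,\ [\phi_a,\phi_4],\ W_a\big),
\]
where $D_a\phi_b$ runs over all nine pairs. Let $\Lambda$ be the constant coefficient linear map
\[
\Lambda S=\Big(F_{bc}-W_a+D_a\phi_4,\quad F_{a4}-[\phi_a,\phi_4]+D_b\phi_c-D_c\phi_b,\quad\sum_\mu D_\mu\phi_\mu\Big).
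\]
The star operator on $2$-forms is conformally invariant, and $\theta^1$ is closed and $g$-coclosed. Hence, after multiplying its scalar component by $-|v|^{-2}$,
\begin{equation}\label{KWS}
\KW(u)=\Lambda S(u)+(\gamma\star F,0)+Z_0\phi^\perp ,
\end{equation}
where $Z_0=O(\ep)$ is a bundle map. It is essential that $\phi_1$ is absent from the last term.

\subsection{The formula}
Let $B$ be the symmetric bilinear form with $B(S,S)=|\Lambda S|^2-|S|^2$. The only terms of $B(S,S)$ containing $W$ are $-2\lan W_a,F_{bc}+D_a\phi_4\ran$.

\begin{lemma}\label{null}
There are a bilinear form $Z$ with coefficients $O(\ep)$ and a gauge invariant $3$-form $\Upsilon(u)$ such that
\[
\fn(u):=B(S,S)-Z(\phi^\perp,S)\quad\text{satisfies}\quad\fn(u)\,\mathrm{vol}=d\Upsilon(u).
\]
The coefficients of $Z$ pairing $\phi_2$ or $\phi_3$ with $W$ are $O(\ep r)$, and
\[
\Upsilon(u)=2\lan F,\phi_1\ran\we\theta^1+O(|\phi^\perp||S|).
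\]
\end{lemma}
\begin{proof}
Expanding the squares,
\begin{align*}
B(S,S)={}&2\Big\lan F,\star\sum_\mu d_A\phi_\mu\we\theta^\mu\Big\ran-2\sum_ae_a\lan[\phi_b,\phi_c],\phi_4\ran\\
&+2\sum_{\mu<\nu}\big(\lan D_\mu\phi_\mu,D_\nu\phi_\nu\ran-\lan D_\mu\phi_\nu,D_\nu\phi_\mu\ran-\lan F_{\mu\nu},[\phi_\mu,\phi_\nu]\ran\big).
\end{align*}
Take
\[
\Upsilon=2\lan F\we\phi\ran-2\sum_a\lan[\phi_b,\phi_c],\phi_4\ran\,\iota_{e_a}\mathrm{vol}-2\sum_{\mu<\nu}\lan\phi_\nu,d_A\phi_\mu\ran\we\star(\theta^\mu\we\theta^\nu).
\]
Then $d\Upsilon-B(S,S)\mathrm{vol}$ consists of the terms in which $d$ falls on the coframe. Since $d\theta^1=0$, the term $\lan F,\phi_1\ran\we\theta^1$ contributes none of them.

Every other coefficient of $\Upsilon$ is bilinear in $(\phi^\perp,S)$. Indeed, $D_4\phi_a=W_a-[\phi_b,\phi_c]$, and the bracket is orthogonal to $\phi_b$ and $\phi_c$. Moreover
\[
\lan[\phi_b,\phi_c],\phi_4\ran=\lan\phi_b,[\phi_c,\phi_4]\ran=-\lan\phi_c,[\phi_b,\phi_4]\ran,
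\]
and one of $b,c$ differs from $1$. Finally, $\lan\phi_b,W_a\ran$ occurs multiplied by $\pm2\theta^4\we\theta^c\we d\theta^4$, which is $O(\ep r)$ by \eqref{parity}.
\end{proof}

For $w=(a,\vp)$ write $S(u+w)=S(u)+S'_uw+Q(w)$ with $Q$ quadratic, and set
\[
\ell_u=2B(S(u),\cdot)-Z(\phi^\perp,\cdot).
\]
If $w$ has compact support in the interior, then $\fn(u+w)-\fn(u)$ and its linear part $\fn'_uw$ both integrate to zero. With $\Delta S=S(u+w)-S(u)$ this gives
\begin{equation}\label{taylor}
\int B(\Delta S,\Delta S)-Z(\vp^\perp,\Delta S)+\ell_u(Q(w))=0 .
\end{equation}
For $u\in\MC$, $|\ell_u|$ is bounded by a multiple of $1/\varrho$ plus an $L^2$ function. So \eqref{taylor} extends by density to all $w\in H^1_0$.

\section{Construction of Approximate Solutions}
For $k\ge0$ let
\[
\la_1=k\coth kr,\qquad\la_2=\la_3=\frac k{\sinh kr},\qquad p=r\la_2 ,
\]
with $\la_a=1/r$ when $k=0$. Then $\la=\diag(\la_1,\la_2,\la_3)$ solves Nahm's equation $\dot\la+\cof\la=0$. It passes from the Nahm pole to the commuting triple $k\Pi$, where $\Pi=\diag(1,0,0)$, in a layer of width $1/k$. On a curved manifold this profile leaves an error of size $\ep k$ in the layer, which we now remove.

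Let $E_1,E_2,E_3$ be the orthonormal frame of $E|_{\pa\tM}$ corresponding to $e_1,e_2,e_3$ under the framing. Write $\om=\sum\om^i_aE_i\theta^a=\om^1E_1+\om^\perp$, and note that $\om^1=\alpha_1$ on $\pa\tM$. We extend the $E_i$, and all functions on $\pa\tM$, to be constant along rays.

\begin{proposition}\label{approx}
For each $k\ge0$ there is a pair $u^0=(A^0,\phi^0)$ on $\{r<\frac25\}$, with $A^0=\om^1E_1+p\,\om^\perp$, such that $u^0-u_*$ is smooth and vanishes on $\pa\tM$. Uniformly in $k$, it satisfies:
\begin{itemize}
\item[i)] $\KW(u^0)=O(\ep)$, $\phi^0_a=\la_aE_a+O(\ep)$ and $\phi^0_4=O(\ep)$;
\item[ii)] $S(u^0)=O(\ep+\ep r^{-1}e^{-kr/2})$;
\item[iii)] the components $F_{bc}$ and $D_\mu\phi_4$ of $S(u^0)$ are $O(\ep)$, and the components $F_{a4}$ and $W_a$ are $O(\ep+\ep ke^{-kr/2})$.
\end{itemize}
\end{proposition}
\begin{proof}
By reflection symmetry, $u_*$ has connection $\om+O(r)$ and components $\phi_a=E_a/r+O(r)$, $\phi_4=nE_1+O(r)$. Here the remainders are smooth and $n=O(\ep)$ is a function on $\pa\tM$. Only $E_1$ appears in $\phi_4$ because $e_4$ lies in the span of $\pa_y$ and $e_1$. Put
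\[
\phi^0_a=\la_aE_a+\psi_a,\qquad\phi^0_4=nE_1,
\]
where the matrix $\psi$ solves $\dot\psi+d\cof_\la(\psi)=-\gamma\dot p\,\om^\perp$ along each ray.

To choose $\psi$ when $k>0$, rescale to $k=1$. The system is regular singular at $r=0$, with exponents $1,-1,-2$, and its right side is $O(r)$. It therefore has a smooth solution vanishing at $0$. As $r\to\infty$ the right side decays exponentially, and the coefficients converge exponentially to a symmetric operator. The growing directions are the symmetric traceless matrices $\Sigma$ supported in the $(2,3)$ block, and for these $\Sigma\sinh r$ is an exact homogeneous solution. Subtracting one of these, we obtain a solution which vanishes at $0$ and converges exponentially at infinity. It is linear in $\om^\perp$. Hence $\psi$ and $e_a\psi$ are $O(\ep)$, and $W_a=-\gamma\dot p\,\om_a^\perp+O(\ep)$. For $k=0$ we take $\psi=0$.

Write $e_ar=rq_a+O(\ep r^2)$ and $q=\sum q_a\theta^a$, where $q_a=O(\ep)$ is a function on $\pa\tM$. We have
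\[
r\dot\la_1=-p\la_2,\qquad r\dot\la_2=-p\la_1,\qquad\dot p=\la_2-p\la_1 .
\]
All the assertions except the bound on $\KW(u^0)$ now follow by inspection.

We compute $\KW(u^0)$ modulo $O(\ep)$. Since $F_{a4}=-\dot p\,\om_a^\perp$, its $(bc)$ components vanish by the choice of $\psi$ and \eqref{parity}. The $(a4)$ components are $F_{a4}-[\phi_a,\phi_4]+(d_A\phi)_{bc}$. On the span of $e_1,e_2,e_3$,
\begin{align*}
d_A\phi={}&p\la_2\,(-q\we\theta^1+\om^2\we\theta^3-\om^3\we\theta^2)E_1\\
&+p\la_1\big((\om^3\we\theta^1-q\we\theta^2)E_2-(\om^2\we\theta^1+q\we\theta^3)E_3\big)+\la_2(\cdots).
\end{align*}
The scalar component is
\[
p\la_2(\om^2_3-\om^3_2-q_1)E_1+p\la_1\big((\om_1^3-q_2)E_2-(\om^2_1+q_3)E_3\big)+\la_2(\cdots).
\]
In both formulas the dots stand for terms orthogonal to $E_1$ and independent of $k$ and $r$. Altogether
\[
\KW(u^0)=p\la_2c_1+p\la_1c_2+\la_2c_3+O(\ep),
\]
where the $c_i$ are independent of $k$ and $r$, $c_1$ is parallel to $E_1$, and $c_2,c_3$ are orthogonal to $E_1$.

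For $k=0$ the three profiles equal $1/r$. Also $\KW(u^0)$ is bounded, because $\KW(u_*)$ is. Thus $c_1=0$ and $c_2+c_3=0$. The equation $c_1=0$ says that
\[
\om^2_2+\om^3_3=0,\qquad q_3=-\om^2_1,\qquad q_2=\om_1^3,\qquad q_1=\om_3^2-\om_2^3 .
\]
These relations show that the scalar component of $c_2$ vanishes. Its $(a4)$ components, which include the term $\om_a^\perp$ from $F_{a4}$, have $(E_2,E_3)$ coordinates
\begin{gather*}
(\om_1^2+q_3,\ \om_1^3-q_2),\qquad(\om_2^2+\om_3^3,\ q_1+\om_2^3-\om_3^2),\qquad(\om_3^2-\om_2^3-q_1,\ \om_2^2+\om_3^3).
\end{gather*}
These vanish as well, so $c_2=c_3=0$.
\end{proof}

\section{Linear Analysis}
\subsection{The Fredholm property}
Let $d_u$ be the infinitesimal gauge action. The operator $d_u^*d_u$ is positive, has indicial roots $-1$ and $2$, and is an isomorphism $\varrho\MH^4\to\varrho^{-1}\MH^2$. Since $\MG$ acts freely, $\MB$ is a Hilbert manifold with slices $\ker d_u^*$; see \cite{M} and \cite[Section 6]{He}. Let $\MD_\gamma$ be the linearization of $\KW$ together with $d_u^*$. We use the theorem of Mazzeo and Witten \cite[Sections 4 and 5]{MW} that $\MD_0:H^1_0\to L^2$ is Fredholm of index $-3\chi(M)$, which here is $0$.

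\begin{proposition}
Equation \eqref{pert} defines a Fredholm section of index $0$ over $\MB$.
\end{proposition}
\begin{proof}
Changing $u\in\MC$ or $\tau$ changes the linearization by a compact operator, so we take $u=u_*$ and $\tau=0$. The quadratic part of \eqref{taylor}, together with \eqref{KWS} and Hardy's inequality, gives for every $\delta>0$
\[
\|d_Aa\|\le\|S'_uw\|\le\|\MD_0w\|+\delta\|w\|_{H^1}+C_\delta\|w\| .
\]
Since $\MD_\gamma w-\MD_0w=\gamma\star d_Aa$ and $|\gamma|<1$, it follows that
\[
\|w\|_{H^1}\le C_\gamma(\|\MD_\gamma w\|+\|w\|).
\]
So $\MD_\gamma$ is elliptic and semi-Fredholm for all $|\gamma|<1$, and its index is that of $\MD_0$. Local elliptic estimates in the metric $\varrho^{-2}g$ give the same statement on $\MH^3$.
\end{proof}

\subsection{The flat metric}
For $p_1,p_2>0$, define $f=\diag(f_1,f_2,f_3)$ by
\[
f_1=(f_3^2+p_1^2)^{1/2},\qquad f_2=(f_3^2+p_2^2)^{1/2},\qquad \dot f_3=-f_1f_2,\qquad f_3(0^+)=+\infty .
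\]
This solves Nahm's equation, and $f_3$ reaches $-\infty$ at time
\[
L(p_1,p_2)=\int_\RR\big((x^2+p_1^2)(x^2+p_2^2)\big)^{-1/2}dx .
\]
By homogeneity, the curve $L=1$ is parametrized by $s=\log(p_1/p_2)\in\RR$. On it, $\min(p_1,p_2)\le\pi$ and $|f_3|\le1/\min(y,1-y)$. Moreover $p_1\to\infty$ as $s\to+\infty$, and $p_2\to\infty$ as $s\to-\infty$. We obtain a line of solutions
\[
u_s=\Big(0,\sum_af_aE_a\,dx_a\Big)
\]
on $E^{(3)}$. Cyclic permutation gives lines on $E^{(1)}$ and $E^{(2)}$.

These three framed bundles are not isomorphic. Indeed, the framings of two of them at $y=1$ differ by the rotation through $\pi$ about a coordinate direction. The lifts of this automorphism to $SU(2)$ over $T$ change sign under those elements of $V$ which reverse that direction. So the automorphism does not lift over $Y$, and is not homotopic to the identity.

\begin{proposition}\label{flat}
For $g=g_0$, the three lines contain all solutions of $\KW(u)=0$ on all framed bundles. At $u_s$, the kernel of the linearization modulo gauge is spanned by $\pa_su_s$, and the cokernel is spanned by $\Xi_s=\sum_a\pa_sf_a\,E_a\,dx_a\we dy$.
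\end{proposition}
\begin{proof}
Here $Z=0$ and $Z_0=0$, and $\Upsilon(u_*)$ vanishes near the boundary. By Lemma \ref{null} and density, $\|S(u)\|=\|\Lambda S(u)\|$ for all $u\in\MC$. For a solution the right side is $|\gamma|\|F\|\le|\gamma|\|S(u)\|$, so $S(u)=0$.

In the frame obtained by parallel transport from $y=0$, we then have $A=0$ and $\phi_4=0$, and $\phi=\phi(y)$ solves Nahm's equation. Equivariance under $V$ makes $\phi$ diagonal. The differences of the squares of its entries are constant. If the two smallest squares agree, then $\phi$ is a permutation of $\la$ and has no second pole. Otherwise $\phi$ lies on one of the three lines.

The quadratic part of \eqref{taylor} shows in the same way that $S'_{u_s}w=0$ for $w$ in the kernel. Then $a=d\xi$, where $\xi=0$ at $y=0$ and $\xi$ is constant at $y=1$. This constant vanishes by equivariance, so we may gauge $a$ away. Now $\vp$ is a diagonal solution of the linearized Nahm equation, hence a combination of $\dot f$, $\pa_{p_1}f$ and $\pa_{p_2}f$. It lies in $H^1_0$ only if it moves neither pole, so it is a multiple of $\pa_sf$.

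The index is $0$, so the cokernel is a line. The $E_a$ component of the linearized $(a4)$ equation has average $-\dot a^a_a+f_ca^b_b+f_ba^c_c$ over $T$, where $a^a_a$ denotes the average of $\lan a(\pa_a),E_a\ran$. Pair this with $\pa_sf_a$, sum over $a$ and integrate by parts. The result is zero, by the linearized Nahm equation for $\pa_sf$.
\end{proof}

\section{A Priori Estimates}
\subsection{The relative energy}
Fix a direction, say $j=1$, a number $k\ge0$, and $u\in\MC$. Trivialize $E$ over $\{r<\frac25\}$ by $A$-parallel transport of the $E_i$ along rays. In this trivialization write $u=u^0+w$ with $w=(a,\vp)$, so that $a(e_4)=0$. Let $\chi(r)$ be a cutoff function equal to $1$ for $r\le\frac15$ and to $0$ for $r\ge\frac14$. Let $M'=\{\frac16\le y\le\frac56\}$, and put
\[
X=S(u)-\chi S(u^0),\qquad\ME=\|X\|^2,\qquad\delta=\|P-k\Pi\|_{M'} .
\]

\begin{proposition}\label{energy}
Uniformly in $k$, $u$ and the framed bundle,
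\begin{gather}
\|a/r\|_{r\le1/3}+\|\vp_4/r\|_{r\le1/3}\lesssim\ME^{1/2}+\ep,\label{hardy}\\
\|\vp\|_{r\le1/3}+\|\phi^\perp\|_{r\ge1/5}\lesssim1+\delta+\ME^{1/2},\label{L2}\\
\ME\lesssim\|\KW(u)\|^2+\ep(1+\delta^2).\label{rel}
\end{gather}
\end{proposition}
\begin{proof}
We may assume that $u$ is smooth and equal to $u^0$ near $\pa\tM$. Such pairs are dense in $\MC$. Along an approximating sequence, the parallel frames converge in $rL^2$ by Hardy's inequality, so $X$ and $\vp$ converge in $L^2$.

Along a ray, $\dot a=\iota_{e_4}(F_A-F_{A^0})+O(\ep|a|)$ and $\dot\vp_4=D_4\phi_4$. Hardy's inequality gives \eqref{hardy}. Integrating along $e_4$ across $\tM$ gives $\|\phi_4\|\lesssim1+\ME^{1/2}$. On $M'$ we have $|\phi_2|+|\phi_3|\lesssim|P-k\Pi|$.

On each ray $\dot\phi+\cof\phi=W$, and the $W$ component of $S(u^0)$ has $L^1$ norm $O(\ep)$. Apply Lemma \ref{ode} of the Appendix, choosing the endpoint in $[\frac13,\frac25]$ to minimize $|P-k\Pi|$. This gives
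\[
\sup_{r\le1/3}|\phi-\la|\lesssim1+\|X\|_{L^2(\text{ray})}+\|P-k\Pi\|_{L^2(\text{ray}\cap M')},
\]
and \eqref{L2} follows. Denote its right side by $K$.

Expanding as in \eqref{taylor}, and writing $\tilde\chi=2\chi-\chi^2$, we have the pointwise identity
\begin{equation}\label{cut}
B(X,X)-Z(\phi^\perp-\chi\phi^{0\perp},X)=\big(\fn(u)-\tilde\chi\,\fn(u^0)\big)-\chi\,\fn'_{u^0}w-\chi\,\ell_{u^0}(Q(w)).
\end{equation}
We integrate the three terms on the right in turn.

By Lemma \ref{null}, the first gives $\int d\tilde\chi\we\Upsilon(u^0)$. On the support of $d\chi$ we have $\Upsilon(u^0)=2k\,d\om^1\we\theta^1+O(\ep)$. The leading term contributes nothing, by Stokes' theorem. So this integral is $O(\ep)$.

For the second, $\int\fn'_{u^0}(\chi w)=0$, and $\ell_{u^0}=O(\ep)$ on the support of $d\chi$. So this integral is $O(\ep\|w\|)$.

For the third, the coefficients of $\ell_{u^0}$ are $O(\ep/r)$. Those acting on the component $W$ are $O(\ep)$, by Proposition \ref{approx} iii) and the structure of $B$ and $Z$. In every other component of $Q(w)$, each term contains a factor $a$ or $\vp_4$. Hence
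\[
|\ell_{u^0}(Q(w))|\lesssim\ep|\vp|^2+\ep\,r^{-1}(|a|+|\vp_4|)|w| .
\]
Using \eqref{hardy} and \eqref{L2} in \eqref{cut}, we conclude that $|\int B(X,X)|\lesssim\ep K^2$.

On the other hand, \eqref{KWS} and $\KW(u^0)=O(\ep)$ give
\[
\|\Lambda X\|\le|\gamma|\,\ME^{1/2}+\|\KW(u)\|+O(\ep K).
\]
Since $\ME=\|\Lambda X\|^2-\int B(X,X)$ and $|\gamma|<1$, we get $\ME\lesssim\|\KW(u)\|^2+\ep K^2$. Absorbing $\ep\ME$ proves \eqref{rel}.
\end{proof}

We also need a bound on commutators. Along $e_4$ we have
\[
(\det\phi)^{\textstyle\cdot}=-|\cof\phi|^2+\lan\cof\phi,W\ran,\qquad|\det\phi|\le|\cof\phi|^{3/2}.
\]
Multiply by the fourth power of a cutoff function, integrate by parts and apply Young's inequality. This gives
\begin{equation}\label{cof}
\|\cof\phi\|_{r\ge R}\lesssim R^{-3/2}+\|W\|_{r\ge R/2},\qquad 0<R\le\tfrac15 .
\end{equation}

Set $\sigma=\ep^{1/2}+|\tau|$.

\begin{proposition}\label{select}
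For every solution $u$ of \eqref{pert} there are a direction $j$ and a number $k\ge0$ for which $\delta\lesssim1$ and $\ME\lesssim\sigma^2$.
\end{proposition}
\begin{proof}
Work first in any one of the three frames. We have $|dP|\lesssim|S|+|\cof\phi|$. The mean of $P$ over $M'$ is diagonal, by $V$-equivariance. The second largest eigenvalue of $P$ is at most $|\cof\phi|^{1/2}$. By \eqref{cof} and Poincar\'e's inequality, there are therefore $k\ge0$ and a coordinate projection $\Pi_i$ of rank one with
\begin{equation}\label{poinc}
\|P-k\Pi_i\|_{M'}\lesssim1+\|S(u)\|_{r\ge1/14}.
\end{equation}

Let $\kappa=\|\phi\|_{M'}$. Proposition \ref{energy}, with the parameter $k$ there equal to $0$, gives $\ME\lesssim|\tau|^2+\ep(1+\kappa^2)$. If $\kappa$ is below a large fixed constant, we are done.

Otherwise $\|\phi_4\|$ and the right side of \eqref{poinc} are $O(1+\ep^{1/2}\kappa)$, which is small compared with $\kappa$. The matrices $P$ in the three frames differ by $O(\ep|\phi|)$, so the index $i$ is the same for all three. Take $j=i$, and take $k$ from \eqref{poinc} in that frame. Then $\delta\lesssim1+\ME^{1/2}$, and \eqref{rel} gives the result.
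\end{proof}

We fix such a choice for each solution, and call $j$ its \emph{direction} and $k$ its \emph{size}. Note that $1+k$ is comparable to $1+\|\phi\|_{M'}$.

\subsection{The flux of a large solution}
A large solution is nearly abelian. The next lemma is a form of Stokes' theorem for nearly abelian connections which needs only $L^2$ bounds.

\begin{lemma}\label{stokes}
Let $A$ be a smooth $SO(3)$ connection on $\tM$, and $m$ a Lipschitz section with $|m|\le1$. Suppose that in some trivialization over $\pa\tM$ we have $m=E_1$, and $A$ pulls back to $\alpha E_1$. Let $\zeta=dx_2\we dx_3+d\xi$ with $|\xi|\lesssim1$, and put
\[
I=\int_{\tM}\lan F_A,m\ran\we\zeta-\int_{\pa\tM}\alpha\we\zeta,\qquad\Delta=(\|F_A\|+\|\alpha\|)\,\|d_Am\| .
\]
If $\|d_Am\|$ is below a fixed small constant, then $\operatorname{dist}(I,2\pi\ZZ)\lesssim\Delta$.
\end{lemma}
\begin{proof}
The form $H=\lan F_A,m\ran$ pulls back to $d\alpha$ on the boundary, and $\|dH\|_{L^1}\lesssim\Delta$ by the Bianchi identity. So $d\xi$ contributes $O(\Delta)$ to $I$, and we may take $\xi=0$. Then $I$ is the mean of
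\[
f(x_2,x_3)=\iint H(\pa_1,\pa_y)\,dx_1dy-\oint\big(\alpha(\pa_1)|_{y=0}-\alpha(\pa_1)|_{y=1}\big)dx_1 .
\]
Stokes' theorem gives $\|df\|_{L^1}\lesssim\|dH\|_{L^1}$. Hence $\|f-I\|_{L^1}\lesssim\Delta$.

Trivialize by parallel transport along $\pa_y$ from $y=0$. The given frame at $y=1$ becomes a map $R:T\to SO(3)$. Define functions on $T$ by
\[
\mu=\int_0^1|d_Am|\,dy,\qquad \nu=|\alpha|_{y=0}+|\alpha|_{y=1}+\int_0^1|F_A|\,dy .
\]
Then $|m-E_1|\le\mu$, and in particular $|RE_1-E_1|\le\mu$. Also $|A|+|dR|\lesssim\nu$, and $\int_T\mu\nu\lesssim\Delta$. Let $\vartheta=\lan R^{-1}\pa_1R,E_1\ran$. Since $F_A(\pa_1,\pa_y)=-\pa_yA(\pa_1)$, integration by parts in $y$ gives
\[
f=\oint\vartheta\,dx_1+O\Big(\oint\mu\nu\,dx_1\Big).
\]

Consider the function $z=R_{22}+R_{33}+i(R_{32}-R_{23})$ on $SO(3)$. At every point of the stabilizer of $E_1$ we have $|z|=2$, and the $1$-form $dz-iz\lan R^{-1}dR,E_1\ran$ vanishes. Hence $|z|=2+O(\mu)$ and $\pa_1z-i\vartheta z=O(\mu\nu)$. Integrating once around the $x_1$ circle, from any starting point, gives
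\[
|z|\,\big|e^{i\oint\vartheta\,dx_1}-1\big|\lesssim\oint\mu\nu\,dx_1 .
\]
Now integrate over $T$ and use the two estimates for $f$. We get $|e^{iI}-1|\int_T|z|\lesssim\Delta$. Finally $\int_T|z|\ge1$ when $\|d_Am\|$ is small.
\end{proof}

\begin{theorem}\label{flux}
There is a constant $k_0$ such that every solution of \eqref{pert} with direction $j$ and size $k\ge k_0$ satisfies
\[
|o_j(g)-\tau_j|\lesssim\sigma\,k^{-1/4}.
\]
\end{theorem}
\begin{proof}
Take $j=1$. As in Proposition \ref{energy}, we argue with smooth approximations to $u$ which equal $u^0$ near the boundary. They solve \eqref{pert} up to an error tending to $0$ in $L^2$, which we suppress.

Let $R=k^{-1/2}$. Let $h(r)$ be a cutoff function equal to $0$ for $r\le R$ and to $1$ for $r\ge2R$, with $|dh|\lesssim1/R$. Put $m=\phi_1/\max(|\phi_1|,k/2)$. Propositions \ref{approx}, \ref{energy} and \ref{select}, together with \eqref{cof}, give the following bounds on $\{r\ge R\}$:
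\begin{equation}\label{outer}
\begin{gathered}
\|S\|\lesssim\sigma,\qquad\|\cof\phi\|\lesssim k^{3/4},\qquad\|\phi^\perp\|+\big\||\phi_1|-k\big\|\lesssim1,\\
\|D_am\|\lesssim\sigma/k,\qquad\|D_4m\|\lesssim k^{-1/4}.
\end{gathered}
\end{equation}

Let $\zeta=\zeta_1=\theta^2\we\theta^3+O(\ep)$ and $\eta=\star\zeta=\theta^1\we\theta^4+O(\ep)$. The form $\eta$ is closed and pulls back to zero on $\pa\tM$, so it is exact. Thus $\zeta'=\zeta+\gamma\eta$ has the same class and the same boundary pullback as $\zeta$. Pairing \eqref{pert} with $hm\eta$ gives
\begin{equation}\label{pair}
\int h\lan F,m\ran\we\zeta'=\int\lan\mathcal T_\tau,m\ran\we\zeta+\int h\lan\phi\we\phi,m\ran\we\zeta-\int h\lan d_A\phi,m\ran\we\eta .
\end{equation}

\emph{The right side.} From the formula for $U_\tau$,
\[
\lan\pa U_\tau/\pa\xi_i,m\ran=\tau_1\delta_{1i}+O\big(|\tau|k^{-1}(1+|\phi^\perp|+||\phi_1|-k|)\big).
\]
So the first integral is $\tau_1+O(\sigma/k)$.

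Since $m$ is parallel to $\phi_1$, the form $\lan\phi\we\phi,m\ran$ has no component containing $\theta^1$, and it is $O(k^{-1}|\cof\phi||\phi^\perp|)$. It pairs only with the $O(\ep)$ part of $\zeta$. So the second integral is $O(\ep k^{-1/4})$.

For the third, let $G$ be the function with $G'(x)=\min(1,2x/k)$ and $G(k)=0$. Then
\[
\lan d_A\phi,m\ran=d\varsigma+\lan\phi^\perp\we d_Am\ran,\qquad\varsigma=G(|\phi_1|)\theta^1+\lan\phi^\perp,m\ran,
\]
and $\|\varsigma\|_{r\ge R}\lesssim1$. The pullback of $\eta$ to a level set of $r$ is $O(\ep r)$. So $dh\we\eta$ is $O(\ep)$, and is supported in a strip of width $R$. It follows that $\int h\,d\varsigma\we\eta=O(\ep R^{1/2})$. In the remaining term, $D_4m$ pairs only with the $O(\ep)$ part of $\eta$, so this term contributes $O(\sigma/k+\ep k^{-1/4})$.

The right side of \eqref{pair} is therefore $\tau_1+O(\sigma k^{-1/4})$.

\emph{The left side.} We remove the boundary layer by setting
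\[
A'=A-\chi p\,\om^\perp,\qquad m'=hm+(1-h)E_1 .
\]
For $r\le\frac15$ we have $A'=\om^1E_1+a$, so $F_{A'}=F_A-F_{A^0}+O(\ep+\ep|a|)$. For $r\ge R$, $p$ and $\dot p$ are smaller than any power of $1/k$, so $F_{A'}-F_A=O(\ep/k)$ in $L^2$ there. Hence $\|F_{A'}\|\lesssim\sigma$. Since $1-h$ is supported in a strip of width $2R$, the left side of \eqref{pair} equals
\[
\int\lan F_{A'},m'\ran\we\zeta'+O(\sigma R^{1/2}).
\]

We claim that $\|d_{A'}m'\|\lesssim k^{-1/4}$. For the term $h\,d_{A'}m$ this follows from \eqref{outer}. The term $(m-E_1)dh$ has norm $O(k^{-1}R^{-1})$, by \eqref{L2}. The term $(1-h)[a,E_1]$ has norm $O(\sigma R)$, by \eqref{hardy}.

On the boundary, $m'=E_1$ and $A'$ pulls back to $\alpha_1E_1$. By Lemma \ref{stokes}, the left side of \eqref{pair} is $o_1(g)+O(\sigma k^{-1/4})$ modulo $2\pi\ZZ$. As $o_1(g)$ and $\tau_1$ are small, the multiple of $2\pi$ is zero.
\end{proof}

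\section{Properness}
We show next that growth of the size is the only source of noncompactness.

\begin{proposition}\label{proper}
Let $g_n\to g$ smoothly in $\MU$, and let $\tau_n\to\tau$ be small. Let $u_n$ be solutions of the corresponding equations \eqref{pert} on a fixed framed bundle, with bounded sizes $k_n$. Then a subsequence converges in $\MB$.
\end{proposition}
\begin{proof}
We may assume that all the $u_n$ have direction $1$. Let $\sigma_0$ be a small fixed upper bound for $\sigma$. The radii $R_i$ below may depend on $\sup k_n$, but not on $n$. We omit the index $n$ where possible.

\emph{Step 1: pointwise bounds.} Return to the variables $(\mathbf A,\Phi)$. Differentiating \eqref{pert} and using the Bianchi identity gives, for every $\beta$,
\[
d_{\mathbf A}\star d_{\mathbf A}\Phi=[\Phi\we\star(F_{\mathbf A}-\Phi\we\Phi)]+O(1+|\Phi|+|\nabla_{\mathbf A}\Phi|),
\]
where the error comes from $\mathcal T_\tau$. By the Bochner formula, $\nabla^*\nabla\Phi+\sum_\mu[\Phi_\mu,[\Phi,\Phi_\mu]]$ is bounded by the same error. Hence $d^*d|\phi|^2\lesssim1+|\phi|^2$. The mean value inequality then bounds $|\phi|$ at the center of a ball by a constant times one plus its root mean square on the ball. In particular, by \eqref{L2}, the $\phi_n$ are uniformly bounded on compact subsets of the interior.

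By Proposition \ref{approx} iii), there is $R_0$ such that $F$, $W$ and $D_4\phi_4$ have norm $O(\sigma_0)$ on $\{r\le R_0\}$. Let $\mathfrak m(R)=\sup_{r=R}r|\phi|$. For $R\le R_0$, apply Lemma \ref{ode} with $k=0$ on almost every ray. For $r\le R$ it gives
\[
|\phi-I/r|+|\phi_4|\lesssim\|(W,D_4\phi_4)\|_{L^1(0,R)}+(1+\mathfrak m(R))/R .
\]
Let $\vartheta\le\frac12$, and take a ball of radius $\vartheta R/2$ centered at a point with $r=\vartheta R$. The root mean square of $|r\phi-I|+r|\phi_4|$ on this ball is then
\begin{equation}\label{rms}
O\big(\vartheta^{-1/2}\sigma_0+\vartheta(1+\mathfrak m(R))\big).
\end{equation}
For a small fixed $\vartheta$, the mean value inequality gives $\mathfrak m(\vartheta R)\le\frac12\mathfrak m(R)+O(1)$. By iteration, $\mathfrak m\lesssim1$ on some interval $(0,R_1]$. Taking now $\vartheta=\sigma_0^{2/3}$ makes \eqref{rms} of order $\sigma_0^{2/3}$.

The curvature has small $L^2$ norm near the boundary, and on all interior balls of a fixed small radius. Uhlenbeck's theorem \cite{U} and elliptic regularity give uniform scale invariant bounds for all covariant derivatives of $\phi$ and $F$. By interpolation, there is $R_2$ such that on $\{r\le R_2\}$ the quantities $\operatorname{dist}(r\phi,SO(3))$, $r|\phi_4|$ and $r^2|S|$ are as small as we wish, provided $\sigma_0$ is small.

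\emph{Step 2: a gauge near the boundary.} On $\{r\le R_2\}$ there is a unique frame of $E$ in which the matrix $\phi$ is symmetric and positive. We call it the polar gauge. The change of gauge is a smooth function of $r\phi$, so it lies in $1+\varrho\MH^3$. From now on $u^0$ denotes the approximate solution with $k=0$, and $w=(a,\vp)=u-u^0$ in the polar gauge.

The antisymmetric parts of the matrices $(D_c\phi_b)_b$ and $W$ determine $a$ algebraically, and the symmetric part of $W$ gives an equation for $\vp$. Thus $r|w|$ is small, and
\[
|a|/r\lesssim|S(u)-S(u^0)|+|\vp|,\qquad\dot\vp+\frac{(\tr\vp)I-\vp}r=O(|W|+|\vp|^2).
\]
On the trace and traceless parts, the operator on the left is $\pa_r+c/r$, with $c=2$ and $c=-1$ respectively. For $\vp\in H^1$ vanishing at $0$,
\[
\int_0^R|\dot\vp+c\vp/r|^2=\int_0^R\big(|\dot\vp|^2+(c^2+c)|\vp/r|^2\big)+\frac cR|\vp(R)|^2 .
\]
By Hardy's inequality the term $|\vp|^2$ can be absorbed. Treating $\vp_4$ with $D_4\phi_4$ as before, we find for $R\le R_2$ that
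\begin{equation}\label{polar}
\|w/r\|^2_{r\le R}\lesssim\|S(u)-S(u^0)\|^2_{r\le R}+R^{-1}\int_{r=R}|\vp|^2 .
\end{equation}

For $R=R_2$ the right side is bounded independently of $n$. In the parallel frame, its first term is bounded by Proposition \ref{select}, since the $k_n$ are bounded. The polar frame differs from the parallel one by $O(r|\phi-I/r|)$, and $S(u^0)=O(\ep/r)$. So the change of frame costs only $O(\ep\|\phi-I/r\|)$, which is bounded by \eqref{L2}.

On each ball of radius comparable to $r$, apply the elliptic estimates in Coulomb gauge relative to $u^0$, and return to the polar gauge. Summing over such balls bounds $w$ in every $\MH^m$ on $\{r\le R_2/2\}$. The change of gauge then gains a derivative, and is of class $1+\varrho\MH^4$. Patch it with Uhlenbeck gauges in the interior, as in \cite[Section 4.4]{DK}. After passing to a subsequence and acting by $\MG$, the $u_n$ are in polar gauge near the boundary, and $u_n-u_*(g_n)$ converges weakly in $\MH^4$ to some $w_\infty$.

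\emph{Step 3: strong convergence.} Put $u'_n=u_*(g_n)+w_\infty$ and $z_n=u_n-u_n'$. The limit $u_\infty=u_*(g)+w_\infty$ is a solution, so $\KW(u_n)-\KW(u'_n)\to0$ in $L^2$.

Apply \eqref{taylor} at $u'_n$ with increment $z_n$. The $z_n$ are bounded in $H^1_0\subset L^4$ and tend to $0$ in $L^2$. Also $|\ell_{u'_n}|$ is bounded by a multiple of $1/\varrho$ plus a fixed $L^2$ function. It follows that $\int B(\Delta S,\Delta S)\to0$. By \eqref{KWS}, $\|\Lambda\Delta S\|\le|\gamma|\|\Delta S\|+o(1)$. Therefore $\Delta S\to0$ in $L^2$.

For each small $R$, the right side of \eqref{polar} for $u_n$ thus converges to the same expression for $u_\infty$, and the latter tends to $0$ with $R$. Hence $z_n\to0$ in $\MH^0$, and by interpolation in $\MH^3$.
\end{proof}

\section{Continuity Method}
\subsection{The count}
We prove parts i) and ii) of Theorem \ref{main}. Suppose that all $o_j(g)$ are nonzero, and write $o=(o_1,o_2,o_3)$. Consider \eqref{pert} along the path
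\[
g_x=g_0+x(g-g_0),\qquad\tau_x=o(g_x)-o(g),\qquad0\le x\le1 .
\]
On this path $o(g_x)-\tau_x=o(g)$, so Theorem \ref{flux} bounds the size of all solutions. By Proposition \ref{proper}, the parametrized moduli space is compact. In particular $\MM^\beta(E,g)$ is compact. Its count equals that of \eqref{pert} for the flat metric and $\tau=-o(g)$.

Now keep the flat metric and replace $\tau$ by $x\tau$, with $0<x\le1$. Then $\sigma=x|\tau|$, so both sides of the inequality in Theorem \ref{flux} are proportional to $x$. The sizes are therefore bounded independently of $x$, and the count does not change. By Proposition \ref{proper}, as $x\to0$ the solutions accumulate on a compact subset of $\MM^\beta(E,g_0)$. By Proposition \ref{flat}, there are no solutions for small $x$ unless $E$ is one of the $E^{(i)}$. This proves i).

Let $E=E^{(3)}$, and define
\[
\Gamma(s)=\int_0^1b(y)\,U_\tau(f_1E_1,f_2E_2,f_3E_3)\,dy,\qquad\text{so that}\quad\Gamma'(s)=\int_{\tM}\lan\mathcal T_\tau(u_s),\Xi_s\ran .
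\]
As $s\to+\infty$, $f_1\to\infty$ on the support of $b$, while $f_2$ and $f_3$ stay bounded. Hence $\Gamma(s)\to(\sgn\tau_1)\infty$. In the same way, $\Gamma(s)\to(\sgn\tau_2)\infty$ as $s\to-\infty$. We can therefore choose an interval $[s_-,s_+]$, containing the accumulation set in its interior, with
\[
\sgn\Gamma'(s_+)=\sgn\tau_1,\qquad\sgn\Gamma'(s_-)=-\sgn\tau_2 .
\]

By Proposition \ref{flat}, the Lyapunov-Schmidt reduction applies along this compact arc. For small $x$ it reduces \eqref{pert} to a single equation
\[
\Gamma'(s)+O(x)=0,\qquad s_-\le s\le s_+ ,
\]
where the constant may now depend on $\tau$. The degree of this equation is $\frac12(\sgn\tau_1+\sgn\tau_2)$. An orientation of the determinant line differs from the one given by $\pa_su_s$ and $\Xi_s$ by a constant sign, because the line of solutions is connected. Since $\tau=-o(g)$, this proves ii) for $i=3$. The other cases follow by cyclic permutation.

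\subsection{Crossing the walls}
We prove iii). For a product metric, $v_j$ is harmonic on $T$, and $\zeta_j=\star_Tv_j/\|v_j\|^2$, where now norms are those of $g_Y$ on $T$. In passing from $y=0$ to $y=1$, both the orientation and $\alpha_j$ change sign. So the two ends contribute equally to \eqref{oj}.

Complete $v_j/|v_j|$ to an oriented orthonormal coframe by $\vartheta,\vartheta'$. Koszul's formula gives
\[
o_j=\frac{2I_j}{\|v_j\|^2},\qquad I_j=-\frac12\int_T|v_j|\,(\vartheta\we d\vartheta+\vartheta'\we d\vartheta').
\]
The functional $I_j$ is defined and smooth for all metrics on $T$ near the flat one, and it is invariant under translations. It vanishes at the flat metric. So does its first derivative, which is the integral of an exact form.

Let $a$ and $b$ now denote small functions of $x_1$, and consider the metric
\[
dx_1^2+e^{2a}dx_2^2+e^{-2a}(dx_3+b\,dx_2)^2 .
\]
The forms $dx_j$ are harmonic for it, and
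\[
I_1=-\tfrac12\int e^{-2a}b',\qquad I_2=-\tfrac12\int e^{-3a}b' .
\]
To first order, the metric agrees with $dx_1^2+e^{2a}(dx_2+b\,dx_3)^2+e^{-2a}dx_3^2$, for which $I_3=\frac12\int e^{3a}b'$. So to second order $(I_1,I_2,I_3)=(1,\frac32,\frac32)\int ab'$.

Given $c\in\RR^3$, put
\[
h_1=2\cos(4\pi x_1)(dx_2^2-dx_3^2)+2c_1\sin(4\pi x_1)\,dx_2dx_3 ,
\]
and define $h_2,h_3$ by cyclic permutation. These tensors are $V$-invariant. They have different frequencies, so they are mutually orthogonal for the translation invariant Hessian of $I_j$. For $g=g_0+s(h_1+h_2+h_3)$ we obtain
\[
o_j(g)=2\pi s^2\big(3(c_1+c_2+c_3)-c_j\big)+O(s^3).
\]
The leading coefficient is an invertible linear function of $c$, so all eight sign patterns occur. This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{noninv}]
The first assertion follows from Theorem \ref{main} and the continuity of the $o_j$. Suppose that $\sum_ic_i(\sgn o_j+\sgn o_l)$ takes the same value on all eight patterns. Then $c_1+c_2=c_2+c_3=c_3+c_1=0$, so $c=0$.

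Finally, take a smooth path joining metrics with different counts. If the sizes of the solutions along it were bounded, Proposition \ref{proper} would make the counts equal. So there is a sequence of solutions with $k_n\to\infty$. We may assume that the metrics converge and that the direction $j$ is constant. By Theorem \ref{flux}, $o_j$ vanishes at the limit metric. By \eqref{L2} and Proposition \ref{select}, $k_n^{-2}\lan\phi_n\otimes\phi_n\ran\to v_j\otimes v_j$ in $L^1$ on compact subsets of the interior.
\end{proof}

\appendix
\section{Stability of Nahm's Equations}
The following estimate makes no smallness assumption, and its constant is independent of $k$.

\begin{lemma}\label{ode}
Let $\phi$ be a locally absolutely continuous $3\times3$ matrix function on $(0,R]$. Suppose that $\dot\phi+\cof\phi=W\in L^1$, and that $\phi-I/r\to0$ as $r\to0$. For $k\ge0$ put
\[
\Theta=\|W\|_{L^1}+|P(R)-k\Pi|+1/R .
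\]
Then $|\phi-\la|\lesssim\Theta$ on $(0,R]$.
\end{lemma}
\begin{proof}
\emph{Singular values.} Let $s_1\ge s_2\ge|s_3|$ be the singular values of $\phi$, signed so that $s_1s_2s_3=\det\phi$. They are Lipschitz functions of $\phi$. Nahm's flow preserves the singular frames and this ordering, so $\dot s_a=-s_bs_c+O(|W|)$ almost everywhere.

The function $\mu=s_2-s_3\ge0$ satisfies $\dot\mu=s_1\mu+O(|W|)$ and $\mu(R)\lesssim\Theta$. Integrating backwards gives $\mu\lesssim\Theta$ and $\int\mu^2\le2\int s_1\mu\lesssim\Theta$.

Put $x=s_1$, $z=\frac12(s_2+s_3)$ and $d=x-z$, so that $z,d\ge0$. Write $\equiv$ for equality up to a function with $L^1$ norm $O(\Theta)$. Then
\[
\dot x\equiv-z^2,\qquad\dot z\equiv-xz,\qquad\dot d\equiv zd .
\]
The functions $\la_1$, $\la_2$ and $\la_1-\la_2$ solve these equations exactly. Denote the differences between the two solutions by $\hat x,\hat z,\hat d$, and their averages by $\bar x,\bar z,\bar d$. The differences vanish at $0$, are $O(\Theta)$ at $R$, and satisfy
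\[
\pa_r\hat d\equiv\bar z\hat d+\bar d\hat z,\qquad\pa_r\hat z\equiv-\bar z\hat d-(\bar d+2\bar z)\hat z .
\]
Up to the same kind of error, it follows that $\pa_r(|\hat d|-|\hat z|)\ge2\bar z|\hat z|$. Hence $\int\bar z|\hat z|\lesssim\Theta$. Since $\pa_r\hat x\equiv-2\bar z\hat z$, we get $|\hat x|\lesssim\Theta$. Since $\pa_r\hat z\equiv-\bar x\hat z-\bar z\hat x$ and $\bar z\le\bar x$, we get $|\hat z|\lesssim\Theta$ as well. Thus $|s_a-\la_a|\le C_1\Theta$ for an absolute constant $C_1\ge1$.

\emph{Singular frames.} Let $J$ be the initial interval on which $\la_2\ge2C_1\Theta$. On $J$ we have $\phi=UP$ with $U\in SO(3)$ and $U(0^+)=I$. Nahm's flow does not move $U$, so $|\dot U|\lesssim|W|/\la_2$. As $\la_2$ is decreasing,
\begin{equation}\label{rot}
|U-I|\lesssim\Theta/\la_2\quad\text{on }J .
\end{equation}

Let $C_2$ be a large constant, and suppose first that $k\le C_2\Theta$. Then both $P$ and $\la$ equal $\la_2I+O(\Theta)$. On $J$ the claim follows from \eqref{rot}. Off $J$, both $\phi$ and $\la$ are $O(\Theta)$.

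Suppose next that $k\ge C_2\Theta$, so that $(0,1/k]\subset J$. The derivatives of $\phi^T\phi$ and $\phi\phi^T$ are both $-2(\det\phi)I+O(\la_1|W|)$. Integrating backwards from $R$, the traceless part of $P^2$ differs from that of $k^2\Pi$ by $O(\la_1\Theta)$. With the bound on the singular values, this gives $|P^2-\la^2|\lesssim\la_1\Theta$.

For $r\le1/k$ we have $\la_1\lesssim\la_2$. Hence $|P-\la|\lesssim\Theta$, and \eqref{rot} proves the claim in this range.

For $r\ge1/k$ we have $\la_1\lesssim k$. The top eigenvector $n$ of $\phi^T\phi$ is then within $O(\Theta/k)$ of the first basis vector. Integrating the traceless part of $\phi\phi^T$ forwards from $1/k$ shows the same for $\phi n/s_1$. So $\phi\,nn^T=\la_1\Pi+O(\Theta)$. Finally,
\[
\phi(I-nn^T)=\la_2(I-\Pi)+O(\Theta).
\]
On $J$ this follows from \eqref{rot}, and off $J$ both sides are $O(\Theta)$.
\end{proof}

\end{document}
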